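\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3.1cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\Af}{\mathbb A}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\rT}{\mathrm T}
\newcommand{\MF}{\mathrm{MF}}
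\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SSup}{SS}
\DeclareMathOperator{\reel}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the vanishing cycles of a critical scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complex of vanishing cycles of a germ of function with arbitrary singularities, its monodromy and the motivic zeta function are determined by the critical locus, regarded as an abstract scheme. We deduce that the cohomological and motivic Donaldson--Thomas invariants of a proper moduli space depend only on its scheme structure and on an orientation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $f$ be a function on a smooth complex variety or on a complex manifold, let $J_f$ be the ideal generated by its partial derivatives, and let $\Crit f$ be the subspace defined by~$J_f$. The complex of vanishing cycles $\phi_f\ZZ$, with its monodromy $\rT$, is supported on $\Crit f$. The formula of Kontsevich proved in \cite{Sabbah,SS} computes its complex cohomology, with the monodromy, from the twisted de~Rham differential $d-df/u$. We will see that much less information is needed: the space $\Crit f$, without any function on it, is enough. This holds for integral coefficients, and also at the motivic level.

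We fix some notation. Let $k$ be a field containing $\CC$. We denote by $L_m$ the affine space of jets
\[
x(\tau)=x_1\tau+\dots+x_m\tau^m,\qquad x_j=(x_{j,1},\dots,x_{j,n})\in\Af^n,
\]
and we grade $k[L_m]$ by giving weight $j$ to $x_{j,i}$. For a power series $a$ in $n$ variables we write $a(x(\tau))\equiv\sum_{j\leq m}a_j\tau^j\bmod\tau^{m+1}$, so that $a_j\in k[L_m]$ has weight $j$. Let $\cM_k^{\hat\mu}$ be the Grothendieck ring of $k$-varieties with an action of a group of roots of unity, in which the class $\LL$ of $\Af^1$ has been inverted \cite{DL01}. If $f(0)=0$, the local motivic zeta function of $f$ is
\[
Z_f(T)=\sum_{m\geq1}[\cX_m]\,\LL^{-mn}T^m\in\cM_k^{\hat\mu}[\![T]\!],\qquad
\cX_m=\{f_1=\dots=f_{m-1}=0,\ f_m=1\}\subset L_m,
\]
where $\mu_m$ acts by rescaling $\tau$. When $f$ is algebraic, $Z_f$ determines the motivic Milnor fibre $-\lim_{T\to\infty}Z_f(T)$, the Hodge spectrum and the topological zeta function.

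\begin{theorem}\label{th:local}
Let $f,g:(\CC^n,0)\to(\CC,0)$ be holomorphic germs with a critical point, not necessarily isolated, at the origin. Let $\iota:(\Crit f,0)\to(\Crit g,0)$ be an isomorphism of germs of complex spaces. Then
\begin{enumerate}
\item\label{th:local1} $\iota^{-1}(\phi_g\ZZ,\rT)\simeq(\phi_f\ZZ,\rT)$;
\item\label{th:local2} for each $m\geq1$, a graded automorphism of $\CC[L_m]$ takes $f_m$ to $g_m$, and
\[
Z_f(T)=Z_g(T).
\]
\end{enumerate}
Assertion \eqref{th:local2} also holds for formal power series with isomorphic Jacobian algebras.
\end{theorem}

Germs in different numbers of variables are compared by adding squares of new variables to one of them, which does not change its critical locus.

For the global statement we use the language of Joyce \cite{Joyce}, which is recalled in \S\ref{subsec:recall}. A d-critical structure $s$ on a scheme $M$ is a compatible way of writing $M$ locally as a critical locus. Moduli spaces of sheaves on Calabi--Yau threefolds carry such a structure. An orientation $o$ of $(M,s)$ is a square root of its canonical bundle. To $(M,s,o)$ are attached a perverse sheaf with monodromy $(\cP_{s,o},\rT)$ \cite{BBDJS} (see also \cite{KL}) and a motive $\MF_{s,o}$ over $M$ \cite{BJM}. Their direct images to a point are the cohomological and the motivic Donaldson--Thomas invariants of $M$. The same objects exist on Artin stacks \cite{BBBJ}.

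\begin{theorem}\label{th:global}
Let $M$ be a proper $\CC$-scheme and let $s,s'$ be any two d-critical structures on~$M$. There is an equivalence $o\mapsto o'$ from the orientations of $(M,s)$ to those of $(M,s')$ such that
\[
(\cP_{s,o},\rT)\simeq(\cP_{s',o'},\rT)\qquad\text{and}\qquad\MF_{s,o}=\MF_{s',o'}.
\]
The same holds if $M$ is a universally closed Artin stack of finite type, for instance one with a proper good moduli space. For the equality of motives, the stack is assumed to satisfy the hypotheses under which they are defined in \cite[Th.~5.14]{BBBJ}.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{th:local} and \ref{th:global}]
We assemble the results of the next sections. Two embeddings of a germ into $(\CC^n,0)$ differ by an automorphism of $(\CC^n,0)$, and such an automorphism induces a graded automorphism of each $L_m$. In Theorem \ref{th:local} we can thus assume that $J_f=J_g$ and that $\iota$ is the identity. Then \eqref{th:local2} follows from Propositions \ref{prop:generic} and~\ref{prop:contact}.

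The partial derivatives of $f+t(g-f)$ lie in $J_f$. By Nakayama's lemma, they generate it for $t$ in a Zariski open subset of $\CC$, which contains $0$ and $1$. Choose a relatively compact simply connected domain $\Delta$ in this subset, containing $0$ and $1$. On a small neighbourhood of the origin, the Jacobian ideal of $f+t(g-f)$ is then independent of $t\in\Delta$, and \eqref{th:local1} follows from Proposition \ref{prop:sheaf}.

In Theorem \ref{th:global}, Lemma \ref{lem:open} shows that $s+t(s'-s)$ is a d-critical structure for all but finitely many $t\in\CC$. The case of schemes is then given by Propositions \ref{prop:transport} and \ref{prop:motive}, and that of stacks is treated in \S\ref{subsec:stacks}.
\end{proof}

The proof gives a way of computing directly from the ideal $I=J_f$. Let $I_m\subset\CC[L_m]$ be the ideal generated by the $a_j$ with $a\in I$ and $j<m$, and set
\begin{equation}\label{eq:Vm}
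V_m(I)=\{F\in\CC[L_m]\text{ of weight }m\mid J_F\subset I_m\}.
\end{equation}
A general element $F$ of this vector space is equivalent to $f_m$ (Proposition \ref{prop:generic}), and $Z_f$ is obtained from the level sets of such polynomials by \eqref{eq:rec1} and \eqref{eq:rec2}. In particular, for algebraic $f$, the theorem of \cite{DL02} and \eqref{eq:rec2} give the Lefschetz numbers of the monodromy on the Milnor fibre $F_{f,0}$:
\[
\sum_i(-1)^i\tr\big(\rT^m\mid H^i(F_{f,0},\CC)\big)=\chi(\{F=1\}),\qquad F\in V_m(I)\text{ general}.
\]
For the twisted de~Rham complex we obtain the following.

\begin{corollary}\label{cor:dR}
Let $f,g$ be regular functions on a smooth complex variety $X$. Assume that $\Crit f=\Crit g$, that this scheme is proper, and that $f,g$ vanish at all its points. Let $(\cV,\nabla)$ be a flat bundle on $X$, regular at infinity. Then, for each $i$,
\[
\mathbf H^i\big(X,(\Omega^\bullet_X\otimes\cV(\!(u)\!),\nabla-df/u)\big)\simeq
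\mathbf H^i\big(X,(\Omega^\bullet_X\otimes\cV(\!(u)\!),\nabla-dg/u)\big)
\]
as $\CC(\!(u)\!)$-vector spaces with the connections $\partial_u+f/u^2$ and $\partial_u+g/u^2$.
\end{corollary}

\begin{proof}
The points $(x,t)\in\Crit f\times\Af^1$ where $J_{f+t(g-f)}\neq J_f$ form a closed set. By properness, its image in $\Af^1$ is finite. Proposition \ref{prop:sheaf} therefore applies on a neighbourhood of $\Crit f$, and identifies the vanishing cycles of $f$ and $g$ with coefficients in $\ker\nabla^{\mathrm{an}}$, with their monodromies. By \cite[Th.~1.1]{Sabbah}, these determine the two connections.
\end{proof}

Let us compare these results with earlier ones. Behrend \cite{Behrend} proved that the Euler characteristic of the Milnor fibre depends only on the critical scheme (and on the parity of $n$), and that the numerical Donaldson--Thomas invariant of a proper moduli space depends only on its scheme structure. Theorems \ref{th:local} and \ref{th:global} are the sheaf-theoretic and motivic forms of these two statements. The sheaf and the motive were known to be determined by the third order neighbourhood of $\Crit f$ \emph{together with the restriction of $f$ to it} \cite{BBDJS,BJM}. The reconstruction theorems of Mather--Yau \cite{MY} and Gaffney--Hauser \cite{GH} likewise use ideals containing $f$.

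For isolated singularities, the pencil joining $f$ to $g$ has constant Milnor number. In that case Theorem \ref{th:local}\eqref{th:local1} and the equality of spectra follow from \cite{LR,Varchenko}, but the equality of motivic zeta functions seems to be new. For non-isolated singularities, Massey's theory of L\^e numbers \cite{Massey} gives the constancy of the homology of the Milnor fibre in such a pencil.

That a weighted homogeneous polynomial is determined by its Jacobian ideal is a classical consequence of Euler's relation and of Mather's lemma (see \cite{Mather,Shoshitaishvili,Donagi}). Our main observation is that this argument applies to \emph{every} function once one passes to jets, since $f_m$ is always weighted homogeneous and its Jacobian ideal depends only on $J_f$.

We make no claim about the Brieskorn lattice or the Bernstein polynomial. Behrend's theorem also covers schemes with a symmetric obstruction theory which are not locally critical loci \cite{PT}, and these are not considered here. The next examples show that $\Crit f$ does not determine the singularity, and that properness cannot be dropped.

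\begin{example}
Let $p$ be a germ with an isolated critical point such that $p\notin J_p$, for instance $p=x_1^5+x_2^5+x_1^2x_2^2$. The germs $f_\lambda=p(x)+\lambda p(y)$, $\lambda\in\CC^*$, have the same Jacobian ideal~$J$. Suppose that $p(y)\equiv af_\lambda\bmod J$. Setting $y=0$ gives $a(0)=0$, and setting $x=0$ then gives $p\in J_p$, a contradiction. So the family is nowhere tangent to a contact orbit. By finite determinacy, the hypersurfaces $f_\lambda^{-1}(0)$ fall into uncountably many isomorphism classes.
\end{example}

\begin{example}
On $\Af^1\times\Gm$, the functions $x^3$ and $zx^3$ have the same critical scheme $\{x^2=0\}$. Their vanishing cycles are local systems of rank two on $\Gm$. The first one is constant. The monodromy of the second one around $z=0$ has the primitive cube roots of unity as eigenvalues. A change of orientation only introduces a sign, so it cannot make them isomorphic.
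\end{example}

\section{Jets and the Jacobian ideal}\label{sec:jets}

In this section all functions are formal power series in $n$ variables over $k$, the maximal ideal is denoted by $\fm$, and $f\in\fm^2$. We write $\nabla f$ for the row vector of partial derivatives of $f$.

\subsection{Preliminary results}
We use Mather's lemma in the following form.

\begin{lemma}\label{lem:orbit}
Let $H$ be a linear algebraic group over $k$, acting linearly on a finite dimensional vector space $V$. Let $C$ be a geometrically connected curve, \'etale over the affine line with coordinate $t$, and let $c:C\to V$ be a morphism. Assume that, locally on $C$, one has $\partial_tc=\eta\cdot c$ for a regular function $\eta$ with values in $\Lie H$. Then $c(C(\bar k))$ lies in one $H(\bar k)$-orbit. If $H$ is unipotent, $c(C(k))$ lies in one $H(k)$-orbit.
\end{lemma}

\begin{proof}
Let $t_o\in C(\bar k)$. In characteristic zero, the equation $\partial_t\gamma=\eta\gamma$, $\gamma(t_o)=1$, has a solution with values in $H$ on the formal neighbourhood of $t_o$. By uniqueness of solutions, $c=\gamma\cdot c(t_o)$ on this neighbourhood. Hence $c$ maps the generic point of $C_{\bar k}$ into the orbit of $c(t_o)$, so that this orbit is independent of $t_o$.

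For $t_o,t_1\in C(k)$, the elements of $H$ taking $c(t_o)$ to $c(t_1)$ form a torsor under the stabilizer of $c(t_o)$. If $H$ is unipotent, this stabilizer is a successive extension of additive groups, and the torsor has a $k$-point.
\end{proof}

The next lemma is a form of the pole assignment theorem of linear control theory \cite{Wonham}.

\begin{lemma}\label{lem:poles}
Let $B$ be an endomorphism of a finite dimensional $k$-vector space $E$ and let $K\subset E$ be a subspace. Let $\Lambda$ be the set of $\lambda\in\bar k$ such that $(B-\lambda)E_{\bar k}+K_{\bar k}\neq E_{\bar k}$. There is a linear map $\varphi:E\to K$ such that the eigenvalues of $B+\varphi$ belong to $\Lambda\cup\{0\}$.
\end{lemma}

\begin{proof}
We use induction on $\dim E$. The case $K=0$ is clear. Otherwise, let $\pi:E\to E'=E/K$ be the projection and $\sigma$ a section of it. Set $B'=\pi B\sigma$ and $K'=\pi BK$. Since $\pi(B-\lambda)E_{\bar k}=(B'-\lambda)E'_{\bar k}+K'_{\bar k}$, the triple $(E',B',K')$ has the same set $\Lambda$. By changing $\sigma$ we can add to $B'$ any linear map with values in $K'$. By induction, we can thus choose $\sigma$ so that the eigenvalues of $B'$ belong to $\Lambda\cup\{0\}$. The endomorphism $\sigma\pi B$ differs from $B$ by a map with values in $K$, and has the same nonzero eigenvalues as $\pi B\sigma$.
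\end{proof}

\subsection{The polynomial $f_m$}
Let $\Gamma$ be the group of graded automorphisms of $k[L_m]$. It is a linear algebraic group, whose elements have the form
\begin{equation}\label{eq:Gamma}
x_j\longmapsto A_jx_j+(\text{terms of weight $j$ in }x_1,\dots,x_{j-1}),\qquad A_j\in\mathrm{GL}_n.
\end{equation}
Its Lie algebra consists of all derivations $\xi=\sum_j\xi_j\cdot\partial/\partial x_j$ in which the vector $\xi_j$ has entries of weight $j$. We set $\xi(\tau)=\sum_j\xi_j\tau^j$. The chain rule gives
\begin{equation}\label{eq:chain}
\frac{\partial f_m}{\partial x_{j,i}}=(\partial_if)_{m-j},\qquad
\xi(f_m)=\text{coefficient of $\tau^m$ in }\nabla f(x(\tau))\cdot\xi(\tau).
\end{equation}

\begin{proposition}\label{prop:generic}
Let $k=\CC$ and $I=J_f$. The set $V_m^\circ$ of those $F\in V_m(I)$ for which $J_F=I_m$ is Zariski open in $V_m(I)$. It contains $g_m$ for each $g$ such that $J_g=I$, and it lies in a single $\Gamma$-orbit.
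\end{proposition}

\begin{proof}
By the graded Nakayama lemma, $F\in V_m^\circ$ if and only if its partial derivatives span the quotient of $I_m$ by its product with the ideal of the origin. This is an open condition. Since $(ab)_j=\sum_ia_ib_{j-i}$, the ideal $I_m$ is generated by the $a_j$ with $j<m$ and $a$ in any system of generators of $I$. So \eqref{eq:chain} shows that $g_m\in V_m^\circ$ if $J_g=I$.

Let $W$ be the part of weight $m$ of $I_m$. For $F\in V_m^\circ$, the map $\xi\mapsto\xi(F)$ sends $\Lie\Gamma$ onto the part of weight $m$ of $J_F$, that is, onto $W$. On the other hand, $V_m(I)\subset W$ by Euler's relation. Let $t\mapsto F_t$ be the line through two points of $V_m^\circ$, and let $C$ be the open set where $F_t\in V_m^\circ$. Over $C$, the maps $\xi\mapsto\xi(F_t)$ form a surjective morphism of vector bundles with target $W\times C$. The section $\partial_tF_t$ of $W\times C$ thus lifts to $\Lie\Gamma$, and Lemma \ref{lem:orbit} applies.
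\end{proof}

\subsection{The case of a non-closed field}
For Theorem \ref{th:global} we have to work at the generic point of a subvariety, where the equivalence between $f_m$ and $g_m$ need not be defined over the residue field. The following criterion will take care of this.

\begin{proposition}\label{prop:rational}
Let $f,g\in\fm^2$ have coefficients in $k\supset\CC$, and let $\Sigma$ be a finite subset of $\CC\smallsetminus\{0,1\}$. Assume that $f+t(g-f)$ and $f$ have the same Jacobian ideal over $\bar k$ for each $t\in\bar k\smallsetminus\Sigma$. Then $f_m$ and $g_m$ lie in the same $\Gamma(k)$-orbit, for each $m\geq1$.
\end{proposition}

\begin{proof}
Set $h=g-f$ and $J=J_f$. Since $J_g=J$, there is a matrix $B$ of power series such that $\nabla h=\nabla f\cdot B$.

\subsubsection*{Step one: choice of $B$}
Let $K$ be the kernel of the surjection $k^n\to J/\fm J$, $v\mapsto\nabla f\cdot v$. Each $v\in K$ is the value at the origin of a syzygy of $\nabla f$. We are therefore free to add to $B(0)$ any linear map with values in $K$. As $\nabla(f+th)=\nabla f\cdot(1+tB)$, the assumption gives
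\[
(1+tB(0))\,\bar k^n+K_{\bar k}=\bar k^n\qquad\text{for }t\in\bar k\smallsetminus\Sigma.
\]
By Lemma \ref{lem:poles}, we can choose $B$ so that each nonzero eigenvalue of $B(0)$ has the form $-1/\sigma$ with $\sigma\in\Sigma$. After a linear change of coordinates defined over $k$, the matrix $B(0)$ is then upper triangular, with diagonal entries $\lambda_1,\dots,\lambda_n\in\CC\smallsetminus\{-1\}$.

\subsubsection*{Step two: a vector field}
Set $F_t=f_m+th_m$, and define $\xi_t\in\Lie\Gamma$ by
\[
\xi_t(\tau)\equiv\frac1m\,\big((1+tB)^{-1}B\big)(x(\tau))\cdot\tau\frac{dx}{d\tau}\quad\bmod\tau^{m+1}.
\]
It is regular in $t$ wherever all $1+t\lambda_i$ are nonzero. By \eqref{eq:chain}, $\xi_t(F_t)$ is the coefficient of $\tau^m$ in
\[
\frac1m\,\nabla h(x(\tau))\cdot\tau\frac{dx}{d\tau}=\frac1m\,\tau\frac{d}{d\tau}h(x(\tau)).
\]
This means that $\xi_t(F_t)=h_m=\partial_tF_t$.

Let $H\subset\Gamma$ be the unipotent subgroup in which the matrices $A_j$ of \eqref{eq:Gamma} are upper triangular with diagonal entries $1$. The linear part of the $j$-th component of $\xi_t$ is $\frac jm(1+tB(0))^{-1}B(0)x_j$. Hence $\xi_t=D_t+\eta_t$, with $\eta_t\in\Lie H$ and
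\[
D_t=\sum_{j,i}\frac jm\,\frac{\lambda_i}{1+t\lambda_i}\,x_{j,i}\frac{\partial}{\partial x_{j,i}}.
\]

\subsubsection*{Step three: removing $D_t$}
Let $C_0$ be a connected component of the complex curve defined by $\rho_i^m=1+t\lambda_i$, $\rho_i\neq0$ $(i=1,\dots,n)$. It has complex points above $t=0$ and $t=1$. Set $C=C_0\otimes_\CC k$, and let $\delta:C\to\Gamma$ be the diagonal automorphism which multiplies $x_{j,i}$ by $\rho_i^{-j}$. It normalizes $H$ and satisfies $\partial_t\delta=-\delta D_t$. Therefore
\[
\partial_t(\delta F_t)=(\delta\eta_t\delta^{-1})(\delta F_t),\qquad\delta\eta_t\delta^{-1}\in\Lie H.
\]
By Lemma \ref{lem:orbit}, the values of $\delta F_t$ at the $k$-points of $C$ lie in one $H(k)$-orbit. Taking points above $0$ and $1$ gives the result.
\end{proof}

\subsection{From $f_m$ to the zeta function}
The automorphisms obtained above need not preserve $f_1,\dots,f_{m-1}$. They nevertheless suffice to compare the classes $[\cX_m]$, by a reparametrization of the kind used for motivic exponential integrals in \cite{DL99}.

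\begin{proposition}\label{prop:contact}
If $f_m$ and $g_m$ are related by a graded automorphism of $k[L_m]$ for each $m\geq1$, then $Z_f(T)=Z_g(T)$ in $\cM_k^{\hat\mu}[\![T]\!]$.
\end{proposition}

\begin{proof}
In $L_j$, consider the $\Gm$-stable subvarieties
\[
Y_j=\{f_j=0\},\qquad N_j=\{f_1=\dots=f_j=0\},
\]
$N_0$ being a point. The complement of $N_{j-1}\times\Af^n$ in $L_j$ is the disjoint union of the sets $S_i$, $1\leq i<j$, on which $f(x(\tau))$ has order $i$. On $S_i$, the substitution $\tau\mapsto\tau+c\tau^{j-i+1}$ preserves $f_1,\dots,f_{j-1}$ and adds $icf_i$ to $f_j$. It is invertible, and $f_i$ is a unit on $S_i$. It thus gives a $\Gm$-equivariant isomorphism
\[
(S_i\cap Y_j)\times\Af^1\simeq S_i,
\]
where the coordinate on $\Af^1$ is $f_j$, of weight $j$.

Fix $m$, and let $\mu_m\subset\Gm$ act on all these varieties. In $\cM_k^{\hat\mu}$, a factor $\Af^d$ with a linear action counts as $\LL^d$. The above isomorphisms give
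\begin{gather}
\LL^{jn}-\LL^n[N_{j-1}]=\LL\,\big([Y_j]-[N_j]\big)\qquad(j\geq1),\label{eq:rec1}\\
[\{f_m=1\}]-[\cX_m]=[Y_m]-[N_m].\label{eq:rec2}
\end{gather}
By assumption, the classes $[Y_j]$ and $[\{f_m=1\}]$ are the same for $f$ and $g$. So are the classes $[N_j]$, by \eqref{eq:rec1} and induction on $j$, and so is $[\cX_m]$, by \eqref{eq:rec2}.
\end{proof}

The cones $Y_m$ and $N_m$ have Euler characteristic one. So \eqref{eq:rec2} also gives the equality $\chi(\{f_m=1\})=\chi(\cX_m)$ used in \S\ref{sec:intro}.

\section{Vanishing cycles in a pencil with constant critical scheme}\label{sec:sheaf}

In this section we use the analytic topology, and $\SSup$ denotes the microsupport \cite{KS}. Recall that $\phi_f\cL[-1]$ is the restriction of $R\Gamma_{\{\reel f\geq0\}}\cL$ to $f^{-1}(0)$.

\begin{proposition}\label{prop:sheaf}
Let $f,h$ be holomorphic functions on a complex manifold $X$, and let $\Delta\subset\CC$ be a simply connected domain. Assume that the Jacobian ideal of $f+th$ is independent of $t\in\Delta$, and that $f$ and $h$ vanish on its zero set $Z$. Let $F=f+th$, regarded as a function on $X\times\Delta$, and let $\cL$ be a local system on $X$, pulled back to $X\times\Delta$. Then
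\begin{enumerate}
\item $(\phi_F\cL,\rT)$ is supported on $Z\times\Delta$, and is the pull-back of a complex with an automorphism on $Z$;
\item for each $t\in\Delta$, the natural morphism $\phi_F\cL_{|Z\times\{t\}}\to\phi_{f+th}\cL_{|Z}$ is an isomorphism.
\end{enumerate}
In particular, the isomorphism class of $(\phi_{f+th}\cL,\rT)$ is independent of $t\in\Delta$.
\end{proposition}

\begin{proof}
Set $v=\reel F$, and let $\Lambda\subset T^*(X\times\Delta)$ be the closure of the set of real multiples of the covectors $dv$. We have $dF=d_xF+h\,dt$. Outside $Z\times\Delta$, the term $d_xF$ does not vanish. Near a point of $Z\times\Delta$ we have $|dh|\leq C|d_xF|$, since the partial derivatives of $h$ belong to the ideal generated by the coefficients of $d_xF$. The \L ojasiewicz gradient inequality gives $|h|^\theta\leq C'|dh|$ for some $\theta\in(0,1)$. Hence $|h|=o(|d_xF|)$ when one approaches $Z\times\Delta$. It follows that
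\begin{equation}\label{eq:Lambda}
\text{over $Z\times\Delta$, the covectors in $\Lambda$ have no component along $\Delta$.}
\end{equation}
In particular, no nonzero covector in $\Lambda$ is conormal to a slice $X\times\{t\}$, whether over $Z\times\Delta$ or not.

The function $v$ has no critical value other than $0$. So $\SSup(\cL_{\{v>\varepsilon\}})\subset\Lambda$ for $\varepsilon>0$. Passing to the inductive limit (see \cite[Ex.~V.7]{KS}) gives $\SSup(\cL_{\{v>0\}})\subset\Lambda$. The same argument applies to $\ZZ_{\{v<0\}}$, so that $\SSup(\ZZ_{\{v\geq0\}})\subset\Lambda$. By \cite[Prop.~5.4.14]{KS}, the complex
\[
\cG=R\Gamma_{\{v\geq0\}}\cL=R\mathcal Hom(\ZZ_{\{v\geq0\}},\cL)
\]
also has its microsupport in $\Lambda$.

The stalks of $\cG$ vanish where $v<0$, and at the points of $\{v=0\}$ where $v$ is a submersion. We thus have a distinguished triangle
\[
\cL_{\{v>0\}}\longrightarrow\cG\longrightarrow\phi_F\cL[-1]\xrightarrow{\ +1\ },
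\]
whose third term is supported on $Z\times\Delta$. Its microsupport lies in $\Lambda$. By \eqref{eq:Lambda} and \cite[Prop.~5.4.5]{KS}, its cohomology sheaves are locally constant along $\Delta$. As $\Delta$ is contractible, pull-back from $Z$ is an equivalence onto the category of such complexes \cite[Prop.~2.7.8]{KS}. This gives the first point.

The inclusion $i_t$ of $X\times\{t\}$ is non-characteristic for $\cG$ and for $\cL$. So $i_t^!\simeq i_t^{-1}[-2]$ on both \cite[Prop.~5.4.13]{KS}. The general formula $i_t^!R\mathcal Hom(A,B)\simeq R\mathcal Hom(i_t^{-1}A,i_t^!B)$ then shows that
\[
i_t^{-1}\cG\longrightarrow R\Gamma_{\{\reel(f+th)\geq0\}}\cL
\]
is an isomorphism. This gives the second point. The morphism occurring there commutes with the monodromy, whence the last assertion.
\end{proof}

\section{Change of d-critical structure}\label{sec:dcrit}

\subsection{Reminder on d-critical loci}\label{subsec:recall}
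Let $M$ be a $\CC$-scheme of finite type. It carries a sheaf of $\CC$-vector spaces $\mathcal S^0_M$, described as follows \cite[\S2.1]{Joyce}. If an open set $R\subset M$ is a closed subscheme, with ideal $I$, of a smooth variety $U$, then $\mathcal S^0_{M|R}$ is the sheaf of classes $f\in\cO_U/I^2$ such that $J_f\subset I$ and $f_{|R^{\red}}=0$. The pair $(U,f)$ is a \emph{chart} for a section $s$ of $\mathcal S^0_M$ if $f$ represents $s$ and $J_f=I$. A global section $s$ is a \emph{d-critical structure} if it has a chart near each point. We will use the following results. The first three also hold for analytic charts.

\begin{enumerate}
\item[(a)] Let $s$ have a chart near $x$, and let the embedding $R\subset U$ be \emph{minimal} at $x$, that is, $T_xM=T_xU$. Then every representative of $s$ on $U$ is a chart near $x$ \cite[Prop.~2.7]{Joyce}.

\item[(b)] There is a line bundle $K_s$ on $M^{\red}$, identified with the restriction of $K_U^{\otimes2}$ on each chart \cite[Th.~2.28]{Joyce}. These identifications are compatible with isomorphisms of charts. For $(U,f)$ and $(U\times\CC^r,f+\sum z_i^2)$, they differ by the factor $(dz_1\wedge\dots\wedge dz_r)^{\otimes2}$. An \emph{orientation} $o$ is a square root of $K_s$. On each chart it defines the double cover $Q\to R$ of isomorphisms between the square roots $o$ and $K_U$.

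\item[(c)] There is a perverse sheaf with an automorphism $(\cP_{s,o},\rT)$, identified on each chart with $(\phi_f\ZZ[\dim U-1]\otimes_{\ZZ/2}Q,\pm\rT)$, where the sign depends only on $\dim U$ \cite[Th.~6.9]{BBDJS}. These identifications are compatible with isomorphisms of charts. For $(U,f)$ and $(U\times\CC^r,f+\sum z_i^2)$, they differ by the Thom--Sebastiani isomorphism.

\item[(d)] There is an element $\MF_{s,o}$ of a quotient $\overline{\cM}{}^{\hat\mu}_M$ of the relative Grothendieck ring $\cM^{\hat\mu}_M$, whose restriction to each chart is
\[
\LL^{-\dim U/2}\odot\big([R]-S_{f|R}\big)\odot\Upsilon(Q)
\]
\cite[Th.~5.10]{BJM}. Here $S_f$ is the motivic nearby cycle of \cite{DL01}, $\odot$ is the convolution product, and $\Upsilon(Q)$ depends only on the isomorphism class of $Q$. Pull-backs and push-forwards are defined on these quotient rings. Hence an element is determined by its restrictions to the members of a finite partition of $M$ into locally closed sets.
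\end{enumerate}

\subsection{Pencils of charts}
Let $s,s'$ be d-critical structures on $M$ and set $s_t=s+t(s'-s)$. Let $R\subset U$ be as above, and let $f,h$ be functions on $U$ which represent $s$ and $s'-s$. We say that $F=f+th$ is a \emph{pencil of charts} at $(x,t_o)\in R\times\CC$ if the coefficients of $d_xF$ generate $I\cO_{U\times\CC}$ near this point.

\begin{lemma}\label{lem:open}
The set of $(x,t_o)$ such that $s_{t_o}$ has a chart near $x$ is Zariski open in $M\times\Af^1$, and there is a pencil of charts at each of its points. If $M$ is proper, then $s_t$ is a d-critical structure for all $t$ outside a finite set.
\end{lemma}

\begin{proof}
Let $(x,t_o)$ belong to this set, and choose $U$ minimal at $x$. The coefficients of $d_xF$ lie in $I\cO_{U\times\Af^1}$. By (a), they generate $I$ near $x$ when $t=t_o$. By Nakayama's lemma, they generate $I\cO_{U\times\Af^1}$ on a Zariski neighbourhood of $(x,t_o)$. This proves the first assertion. If $M$ is proper, the complement of our open set has a closed image in $\Af^1$, and this image does not contain $0$.
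\end{proof}

Properness will not be used again. From now on, $M$ is of finite type, and we assume that $s_t$ is a d-critical structure for all $t$ outside a finite set $\Sigma\subset\CC\smallsetminus\{0,1\}$. We fix a simply connected domain $\Delta\subset\CC\smallsetminus\Sigma$ containing $0$ and $1$.

The next lemma is a version with a parameter of the comparison of charts in \cite[\S2.3]{Joyce}.

\begin{lemma}\label{lem:charts}
Let $(U,F)$ and $(V,G)$ be two pencils of charts at $(x,t_o)$. There exist a pencil of charts $(U_0,F_0)$ at this point and isomorphisms of analytic germs
\[
U\times\Delta\simeq U_0\times\CC^r\times\Delta,\qquad V\times\Delta\simeq U_0\times\CC^{r'}\times\Delta,
\]
which preserve $t$, induce the identity on $M\times\Delta$, and take $F$ and $G$ to $F_0+\sum_{i\leq r}z_i^2$ and $F_0+\sum_{i\leq r'}z_i^2$.
\end{lemma}

\begin{proof}
Choose coordinates $(y,z)$ on $U$ such that $U_0=\{z=0\}$ contains $M$ near $x$ and is minimal at $x$. By (a), the restriction $F_0$ of $F$ to $U_0$ is a pencil of charts. We can therefore write $\nabla_zF_{|z=0}=\nabla_yF_0\cdot a$ for some matrix $a(y,t)$. After replacing $y$ with $y-az$, we have
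\[
F=F_0+{}^{t}\!z\,q(y,z,t)\,z,
\]
with $q$ symmetric. The kernel of the Hessian of $F(\cdot,t_o)$ at $x$ is $T_xM=T_xU_0$, so $q$ is invertible. Completing the squares gives the first isomorphism.

We treat $(V,G)$ in the same way. Two minimal embeddings are isomorphic, so we can take $V_0=U_0$. It remains to transform $G_0$ into $F_0$ by an automorphism which preserves $t$ and is the identity on $M\times\Delta$. Since both represent $s_t$, we have $F_0-G_0={}^{t}\!w\,e\,w$ for some matrix $e(y,t)$, where $w$ is the column of the derivatives $\partial G_0/\partial y_i$. Taylor's formula reads
\[
G_0(y+v,t)=G_0(y,t)+{}^{t}\!w\,v+{}^{t}\!v\,b(y,v,t)\,v.
\]
By minimality, $I\subset\fm_x^2$. So the Hessian of $G_0$ vanishes at $x$, and $b(x,0,t)=0$. The implicit function theorem now gives a holomorphic matrix $A(y,t)$ such that
\[
A+{}^{t}\!A\,b(y,Aw,t)\,A=e.
\]
The map $y\mapsto y+Aw$ takes $G_0$ to $F_0$. It is the identity modulo $I$, and it is invertible since $I\subset\fm_x^2$.
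\end{proof}

\subsection{Orientations and perverse sheaves}

\begin{proposition}\label{prop:transport}
The line bundles $K_{s_t}$, $t\in\Delta$, are the restrictions of a holomorphic line bundle $K$ on $M^{\red}\times\Delta$. Each orientation $o$ of $(M,s)$ extends, uniquely up to a unique isomorphism, to a square root of $K$. If $o'$ is the restriction of this extension to $t=1$, then $o\mapsto o'$ is an equivalence, and $(\cP_{s,o},\rT)\simeq(\cP_{s',o'},\rT)$.
\end{proposition}

\begin{proof}
By (b), the transition functions of $K_{s_t}$ between two pencils of charts are expressed by the Jacobian determinants of the isomorphisms in Lemma \ref{lem:charts}. They are thus holomorphic in $(x,t)$, and they define $K$.

A square root of a line bundle is the same as a double cover of the complement of the zero section which is non-trivial on each fibre. Since $\Delta$ is contractible, restriction to any slice is an equivalence from the square roots of $K$ to those of $K_{s_t}$. The latter are algebraic by the Riemann existence theorem. We obtain orientations $o_t$ for all $t\in\Delta$, and we set $\cP_t=\cP_{s_t,o_t}$.

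Let $(U,F)$ be a pencil of charts on $R\times\Delta'$, where $\Delta'\subset\Delta$ is a disc. The double covers attached to the $o_t$ form a double cover $Q$ of $R\times\Delta'$. By Proposition \ref{prop:sheaf}, the complex $\phi_F\ZZ[\dim U-1]\otimes_{\ZZ/2}Q$ is a pull-back from $R$, and its restriction to $R\times\{t\}$ is $\cP_{t|R}$. This gives a transitive system of isomorphisms
\begin{equation}\label{eq:transport}
\cP_{t|R}\xrightarrow{\ \sim\ }\cP_{t'|R}\qquad(t,t'\in\Delta'),
\end{equation}
which commute with $\rT$.

Locally, these isomorphisms do not depend on the pencil of charts. Indeed, the Thom--Sebastiani isomorphism is induced by the external product of local cohomology, so it commutes with restriction to a slice. By (c) and Lemma \ref{lem:charts}, the transition isomorphisms of the $\cP_t$ between two pencils of charts are therefore the restrictions of a single isomorphism, defined near $(x,t_o)$ in $M\times\Delta$. Being a morphism between pull-backs, it is itself a pull-back, and it commutes with \eqref{eq:transport}.

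Fix a path from $0$ to $1$ in $\Delta$. Given $x\in M$, subdivide the path and compose finitely many isomorphisms \eqref{eq:transport}. This gives an isomorphism $\cP_0\simeq\cP_1$ near $x$, whose germ at $x$ is independent of the subdivision and of the charts. Morphisms of perverse sheaves form a sheaf, so these local isomorphisms glue.
\end{proof}

\subsection{Motives}

\begin{proposition}\label{prop:motive}
With $o'$ as in Proposition \ref{prop:transport}, we have $\MF_{s,o}=\MF_{s',o'}$.
\end{proposition}

\begin{proof}
By (d) and Noetherian induction, it is enough to prove that each integral closed subscheme of $M$ has a dense open subset $W$ on which the two motives agree.

Choose $W$ so that $\dim T_xM$ is constant on $W$, and choose an embedding $R\subset U$ which is minimal at one point of $W$. After shrinking, we have $W\subset R$, the embedding is minimal at all points of $W$, and $s,s'$ are represented by functions $f,g$ on $U$. By (a), $F=f+t(g-f)$ is a pencil of charts at each closed point of $W\times(\Af^1\smallsetminus\Sigma)$. In other words, the support of the coherent sheaf $I\cO_{U\times\Af^1}/(d_xF)$ does not meet the scheme $W\times(\Af^1\smallsetminus\Sigma)$. In particular, $(U,f)$ and $(U,g)$ are charts for $s$ and $s'$ near $W$, and we can use them in (d).

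The double covers $Q$ attached to $o$ and $o'$ restrict on $W$ to two slices of a double cover of $W\times\Delta$. They are thus isomorphic topologically, hence algebraically. It remains to compare $S_{f|W}$ and $S_{g|W}$.

Let $k=\CC(W)$, and let $x$ be the tautological $k$-point of $U_k$. The completed local ring of $U_k$ at $x$ is a ring of power series over $k$, in which $f$ and $g$ belong to $\fm^2$. For each $t\in\bar k\smallsetminus\Sigma$, the point $(x,t)$ lies over $W\times(\Af^1\smallsetminus\Sigma)$. So the Jacobian ideal of $f+t(g-f)$ at $x$ is generated by $I$, and the assumption of Proposition \ref{prop:rational} holds. By this proposition and Proposition \ref{prop:contact}, $f$ and $g$ have the same local zeta function at $x$ in $\cM_k^{\hat\mu}[\![T]\!]$.

These local zeta functions are the fibres, at the generic point of $W$, of the relative zeta functions whose limits define $S_f$ and $S_g$. Hence $S_f$ and $S_g$ have the same image in $\cM_k^{\hat\mu}$. This ring is the inductive limit of the rings $\cM_{W'}^{\hat\mu}$, where $W'$ runs over the dense open subsets of $W$. So $S_f$ and $S_g$ agree on one of these subsets.
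\end{proof}

\subsection{End of the proof of Theorem \ref{th:global}: the case of stacks}\label{subsec:stacks}
Let $\fM$ be a universally closed Artin stack of finite type. A d-critical structure on $\fM$ is a compatible system of d-critical structures on the schemes $M$ which are smooth over $\fM$. The existence of a chart near a point is a local condition for the smooth topology \cite[Prop.~2.8]{Joyce}. The open sets of Lemma \ref{lem:open} thus descend to an open subset of $\fM\times\Af^1$. The image $\Sigma$ of its complement in $\Af^1$ is closed and contains neither $0$ nor $1$, so it is finite. We fix $\Delta$ as above, and apply Propositions \ref{prop:transport} and \ref{prop:motive} with this same $\Delta$ to all $M$ of finite type.

The canonical bundle, the orientations and the perverse sheaf on $\fM$ are obtained by descent from those on the schemes $M$ (see \cite[\S2.8]{Joyce} and \cite[Prop.~4.5, Th.~4.8]{BBBJ}). For a smooth morphism $M'\to M$, the descent isomorphisms are characterized on charts related by a smooth morphism $U'\to U$ which preserves the functions. There they are given by $K_{U'}\simeq K_U\otimes K_{U'/U}$ and by smooth base change for vanishing cycles. Locally in the analytic topology, $M'$ is the product of $M$ with a polydisc. A pencil of charts on $M$ then gives one on $M'$, and both isomorphisms are defined for the whole pencil. It follows that the line bundles $K$, their square roots and the isomorphisms \eqref{eq:transport} are compatible with descent. This gives the equivalence $o\mapsto o'$ and the isomorphism $(\cP_{s,o},\rT)\simeq(\cP_{s',o'},\rT)$ on~$\fM$.

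Lastly, by \cite[Th.~5.14]{BBBJ}, the motive of $(\fM,s,o)$ is the unique element whose pull-back to each $M$, smooth of relative dimension $d$ over $\fM$, is $\LL^{d/2}$ times the motive of $M$ with the induced structure and orientation. The equality $\MF_{s,o}=\MF_{s',o'}$ on $\fM$ therefore follows from Proposition \ref{prop:motive}.\qed

\end{document}
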